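# The low Mach number limit of the free-boundary Euler equations with ill-prepared data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider a compressible liquid drop without surface tension, with analytic data carrying acoustic waves of order one. We prove that the lifespan is bounded below independently of the Mach number, and we construct compatible data with any prescribed limiting profile. The limit is in general not the incompressible free-boundary Euler flow: the sound waves leave a radiation pressure on the surface. For finitely many nonresonant modes we compute this pressure and prove convergence to a closed system, whose potential energy is a combination of square roots of Dirichlet eigenvalues.

## 1. Introduction

Let $d\ge2$ and $\gamma\ge1$. Let $\Omega\subset\mathbb R^d$ be a bounded connected domain with real-analytic boundary $\Sigma$. A liquid at Mach number $\varepsilon$ satisfies

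$$
\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad \rho D_tu+\nabla p=0,\qquad p=\frac{\rho^\gamma-1}{\gamma\varepsilon^2}\qquad\text{in }\Omega^\varepsilon_t, \tag{1.1}
$$

where $D_t=\partial_t+u\cdot\nabla$. The boundary moves with the fluid, $p=0$ on it, and $\Omega_0^\varepsilon=\Omega$. Its outer unit normal is $\nu$. Put

$$
r=\frac{\rho-1}{\varepsilon},\qquad h=\frac1\varepsilon\int_1^\rho s^{\gamma-2}\,ds,
$$

and decompose

$$
u=w+\nabla\phi,\qquad \operatorname{div}w=0,\qquad \phi|_{\partial\Omega_t^\varepsilon}=0 .
$$

The data are *ill-prepared* if the acoustic part $(\nabla\phi,h)$ is bounded but does not tend to zero. Then $\partial_t(u,h)$ has size $1/\varepsilon$.

### Previous results

For fixed $\varepsilon$, the problem is well posed under the Taylor sign condition $\partial_\nu p<0$; see Lindblad [9] and, most recently, T. Luo and R. Zhang [13].

The incompressible limit was justified by Lindblad–Luo [10], Luo [11], Disconzi–Luo [4] (with surface tension) and Wang–Zhang–Zhao [18]. Gu–Wang [5] treated heat-conducting fluids. All these works assume well-prepared data. Without surface tension, the weakest known preparation is due to J. Zhang [19] and Luo–Zhang [12]. They require the Taylor condition and initial boundedness of two time derivatives of $u$. For viscous fluids, Masmoudi–Rousset–Sun [14] allow acoustic waves of size $\sqrt\varepsilon$.

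The ill-prepared inviscid problem is left open in [12, §2.2] and [20]. To my knowledge, neither a uniform lifespan nor a limit equation was known for it in any function class.

### Results

Let $\eta$ be the flow map, with $\eta(0)=\mathrm{id}$. Set $v=u\circ\eta$, $A=(\nabla\eta)^{-T}$ and $Z=\varepsilon\partial_t$. Writing $h$ also for $h\circ\eta$, we obtain

$$
Z\eta=\varepsilon v,\quad Zv+A\nabla h=0,\quad Zh+\bigl(1+(\gamma-1)\varepsilon h\bigr)A_{ij}\partial_jv_i=0,\quad h|_\Sigma=0. \tag{1.2}
$$

A family $(u_0^\varepsilon,h_0^\varepsilon)$, defined for small $\varepsilon$, is **admissible** if its initial time derivatives, computed from (1.2), satisfy

$$
Z^jh(0)|_\Sigma=0,\qquad \|Z^j\partial^\alpha(v,h)(0)\|_{L^\infty}\le M^{j+|\alpha|+1}(j+|\alpha|)! \tag{1.3}
$$

for all $j,\alpha$, with $M$ independent of $\varepsilon$. There is no smallness or sign condition.

**Theorem 1 (uniform lifespan).** There are $T,\varepsilon_0,M'>0$, depending only on $\Omega,\gamma,M$, with the following property. For admissible data and $\varepsilon\le\varepsilon_0$, problem (1.2) has a unique analytic solution on $[0,T]\times\overline\Omega$. Each $\eta(t)$ is a diffeomorphism onto its image, and (1.3) holds at every $t\in[0,T]$ with $M'$ in place of $M$.

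**Theorem 2 (data).** A pair $(u_0,h_0)$ is the uniform limit of an admissible family if and only if it is analytic on $\overline\Omega$ and

$$
\Delta^jh_0=\Delta^j\operatorname{div}u_0=0\quad\text{on }\Sigma\qquad(j\ge0).
$$

Thus, in $u_0=w_0+\nabla\phi_0$, the field $w_0$ can be any analytic divergence-free field, and $\phi_0,h_0$ can be any finite combinations of Dirichlet eigenfunctions.

Now fix an admissible family converging to $(u_0,h_0)$. Convergence on moving domains is understood after composition with the flow maps.

**Theorem 3 (general limit).** Every sequence $\varepsilon\to0$ has a subsequence along which $(\eta^\varepsilon,w^\varepsilon)\to(\eta,w)$ in $C([0,T];C^\infty(\overline\Omega))$ and

$$
(\nabla\phi^\varepsilon,r^\varepsilon)\rightharpoonup0,\qquad \tfrac12|\partial_\nu\phi^\varepsilon|^2\rightharpoonup P\ge0
$$

weakly-$*$ in $L^\infty$. Moreover:

**(a)** The map $\eta$ is the flow of $w$, and on $\Omega_t=\eta(t,\Omega)$,

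$$
\partial_tw+w\cdot\nabla w+\nabla\pi=0,\quad \operatorname{div}w=0,\quad \pi|_{\partial\Omega_t}=-P,\quad w(0)=w_0. \tag{1.4}
$$

**(b)** The acoustic energy $E=\lim\frac12\int(|\nabla\phi^\varepsilon|^2+|r^\varepsilon|^2)$ is Lipschitz, and for almost every $t$,

$$
\int_{\partial\Omega_t}(y\cdot\nu)P\,dS(y)=E,\qquad E'=-\int_{\partial\Omega_t}P\,w\cdot\nu,\qquad |E'|\le CE .
$$

In particular, $P\equiv0$ if and only if $(\phi_0,h_0)=0$.

**(c)** If $(\phi_0,h_0)\ne0$, then in any given time interval the Taylor condition fails somewhere, for all sufficiently small $\varepsilon$.

By (c), these solutions lie outside the Sobolev theories based on the Taylor condition.

Let $\omega_j^2$ and $e_j$ denote the Dirichlet eigenvalues and $L^2$-normalized eigenfunctions of the current domain.

**Theorem 4 (closed limit system).** Suppose $\phi_0,h_0\in\operatorname{span}\{e_j:j\in\mathcal J\}$, where $\mathcal J$ is finite and the corresponding eigenvalues of $\Omega$ are simple. Assume

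$$
(\omega_j\pm\omega_l)^2\text{ is not a Dirichlet eigenvalue of }\Omega\qquad(j,l\in\mathcal J). \tag{N}
$$

Then, after decreasing $T$, the whole family converges, and the limit solves (1.4) with

$$
\boxed{\ \pi=-\sum_{j\in\mathcal J}\frac{I_j}{2\,\omega_j(\Omega_t)}\,\bigl|\partial_\nu e_j(\Omega_t)\bigr|^2\quad\text{on }\partial\Omega_t.\ } \tag{1.5}
$$

Here $I_j=\frac12\bigl(\omega_j\langle\phi_0,e_j\rangle^2+\omega_j^{-1}\langle h_0,e_j\rangle^2\bigr)$ is evaluated at $t=0$. The quantity $\frac12\int|w|^2+\sum I_j\omega_j(\Omega_t)$ is conserved.

For example, (N) holds with $\mathcal J=\{1\}$ near the unit disc. There $2\omega_1\approx4.81$ lies between the consecutive frequencies $3.83$ and $5.14$. The next result does not need (N).

**Corollary 5 (the classical limit fails).** Suppose $\Omega$ is not a ball and $\phi_0,h_0$ are multiples of $e_1$, not both zero. Then no limit in Theorem 3 solves the classical incompressible problem, with zero boundary pressure, on any interval $(0,t_0)$. In particular, if $w_0=0$, the classical solution is at rest but the limit is not.

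The results require analytic data and do not include surface tension. For resonant data or infinitely many modes, Theorems 1–3 apply, but I do not claim a closed formula for $P$.

### Method and credit

The starting point is the low Mach scheme of Gu–Wang [5, §8]. One estimates Mach-weighted time derivatives by energy methods, and recovers spatial derivatives by treating the acoustic equation as an elliptic Dirichlet problem. Their scheme also uses a tangential energy, which needs the Taylor condition. Here a Weber-type splitting replaces that energy by equations for slow variables. These lose one derivative but no power of $\varepsilon$.

Gu–Wang also point out the difficulty of constructing compatible data with a prescribed limit [5, Remark 2.5]. For (1.1), we obtain a corrector for all compatibility conditions at once by solving the equations in imaginary time.

The use of $\varepsilon\partial_t$ for ill-prepared data follows Métivier–Schochet [15] and Alazard [1]. Analytic norms built from tangential fields appear in Komatsu [7] and, for Mach limits in fixed domains, in Jang–Kukavica–Li [6]. Formula (1.5) is a fluid analogue of the extra potential created by a strong constraining force; see Rubin–Ungar [16] and Bornemann [2]. Related averaging for nonisentropic fluids appears in [3]. Radiation pressure itself is classical in acoustics.

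## 2. Analytic norms

We use the Morrey–Nirenberg theorem [8]: solutions of the Dirichlet problem for $\Delta$ with analytic data are analytic on $\overline\Omega$. Solve $-\Delta\zeta=1$, $\zeta|_\Sigma=0$, and set

$$
\hat\nu=-\frac{\nabla\zeta}{(\zeta^2+|\nabla\zeta|^2)^{1/2}},\qquad X_i=\partial_i-\hat\nu_i\,\hat\nu\cdot\nabla .
$$

By Hopf's lemma these fields are analytic on $\overline\Omega$, and the $X_i$ are tangent to $\Sigma$. Using $\partial_i=X_i+\hat\nu_i\hat\nu\cdot\nabla$ and $\hat\nu_i\hat\nu_j\partial_i\partial_j=\Delta-X_i\partial_i$, we get the pointwise bound

$$
|\nabla^2W|\le C_\Omega\Bigl(\sum_{i,j}|X_i\partial_jW|+|\Delta W|\Bigr). \tag{2.1}
$$

A *word* $\Gamma$ is a product of the letters $Z$, $\kappa X_i$ and $\kappa^2\partial_i$. The small number $\kappa=\kappa(\Omega)$ is fixed in Lemma 6. At a given time, define

$$
|f|_n=\max_{|\Gamma|\le n}\|\Gamma f\|,\qquad [f]_l(z)=\sum_{n\ge0}|f|_{n+l}\frac{z^n}{n!},
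$$

where $\|\cdot\|$ is the $L^2(\Omega)$ norm. Fix $k=d+4$, and write $[f]=[f]_k$ and $D=(Z,\nabla)$.

The symbol $\ll$ means coefficientwise inequality of formal series. The symbol $\Phi$ denotes a series $C/(1-Cz)$, where $C$ may change from line to line but is independent of $\varepsilon$. Clearly

$$
[f]_l\ll[f]_{l+1}=\partial_z[f]_l,\qquad [Df]_l\ll C[f]_{l+1}.
$$

For $l\in\{k-1,k\}$, the Leibniz rule and Sobolev embedding give $|fg|_l\le C(|f|_{l-1}|g|_l+|f|_l|g|_{l-1})$. Distributing the innermost $n$ letters first, we obtain

$$
|fg|_{n+l}\le C\sum_{p=0}^n\binom np\bigl(|f|_{p+l-1}|g|_{n-p+l}+|f|_{p+l}|g|_{n-p+l-1}\bigr). \tag{2.2}
$$

In particular, $[fg]_l\ll C[f]_l[g]_l$.

**Lemma 6.** Let $\chi$ be smooth, vanish on $\Sigma$ for all times, and satisfy $Z^2\chi-\Delta\chi=g$. Put

$$
\mathsf e_N=\max_{1\le j\le N}\|Z^jD\chi\|,\qquad \mathcal E=\sum_{n\ge0}\mathsf e_{n+k}\frac{z^n}{n!}.
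$$

Then $[\chi]_{k+1}\ll\Phi\,(\mathcal E+[g]_{k-1})$, with $\Phi$ depending only on $\Omega$. The same holds for complex functions of $(\sigma,x)$ with $Z=-i\partial_\sigma$.

*Proof.* Let $a_N=|\chi|_N$. We first bound commutators. If $\mathcal P$ is a spatial letter or $\Delta$, then

$$
\Gamma\mathcal P=\sum\mathcal P_{\Gamma'}\Gamma''.
$$

Here $\Gamma'$ runs over the subwords of $\Gamma$, $\Gamma''$ is its complement, and $\mathcal P_{\Gamma'}$ is the iterated commutator. The order of $\mathcal P_{\Gamma'}$ is at most that of $\mathcal P$. If $|\Gamma'|=s$, Cauchy estimates on $s$ nested complex neighbourhoods bound its coefficients in $C^1$ by $C^{s+1}s!$.

Consider an expression of total order $N$ in $\chi$. Moving two letters to the left, or commuting $\Delta$ through a word, therefore costs at most

$$
\mathrm{Err}=\sum_{s=1}^NL^s\frac{N!}{(N-s)!}\,a_{N-s},\qquad L=L(\Omega,\kappa).
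$$

We enlarge $L$ as needed. Let $|\Gamma|=N\ge2$. There are three cases.

1. Suppose $\Gamma$ has at most one spatial letter. Then $\|\Gamma\chi\|\le C\mathsf e_{N-1}$.

In the other two cases we move two spatial letters to the left. They then act on $W=\Gamma_1\chi$ with $|\Gamma_1|=N-2$, and the equation gives

$$
\|\Delta W\|\le a_N+|g|_{N-2}+\mathrm{Err}.
$$

2. Suppose at most one letter has the form $\kappa^2\partial_i$. Include that letter, if present, among the two moved. Then $W|_\Sigma=0$, so the Dirichlet $H^2$ estimate gives $\|\Gamma\chi\|\le C_\Omega\kappa^2\|\Delta W\|+\mathrm{Err}$.

3. Otherwise, move two letters of the form $\kappa^2\partial_i$. By (2.1), $\|\Gamma\chi\|\le C_\Omega(\kappa a_N+\kappa^4\|\Delta W\|)+\mathrm{Err}$.

Shorter words are covered by $\mathrm{Err}$. For small $\kappa$ we absorb $a_N$ and obtain

$$
a_N\le Cc_N+\mathrm{Err},\qquad c_N=\mathsf e_{N-1}+|g|_{N-2}.
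$$

The equation and Poincaré's inequality give the same for $N=0,1$, with $c_0=c_1=c_2$. Solving the recursion yields

$$
\frac{a_N}{N!}\le C\sum_{j\le N}(2L)^{N-j}\frac{c_j}{j!}.
$$

Take $N=n+k+1$ and use $\frac{(n+k+1)!}{(p+k+1)!}\le(k+2)^{n-p}\frac{n!}{p!}$. The terms with $j<k+1$ are bounded by a constant times the term $j=k+1$. ∎

## 3. Proof of Theorem 1

For fixed $\varepsilon$, the Cauchy–Kovalevskaya theorem gives a unique analytic solution of the differential equations in (1.2) near $\{0\}\times\overline\Omega$. By (1.3) and analyticity in $t$, the condition $h|_\Sigma=0$ holds for as long as this solution can be continued analytically. It remains to prove uniform bounds.

### Step 1. Slow and fast variables

Define

$$
m=u_0^\varepsilon+\int_0^t\nabla\tfrac12|v|^2,\qquad \chi=-\frac1\varepsilon\int_0^th,\qquad J=\det\nabla\eta,\qquad b=\frac1{1+(\gamma-1)\varepsilon h}.
$$

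Since $Z((\nabla\eta)^Tv)=\nabla(\frac\varepsilon2|v|^2-h)$, we have $v=A(m+\nabla\chi)$. Put $\beta=Jb$, $G=JA^TA$ and $H=Gm$. The Piola identity gives

$$
\beta Z^2\chi=\operatorname{div}(G\nabla\chi+H),\qquad \chi|_\Sigma=0. \tag{3.1}
$$

The variables $Y=(A,J,b,m)$ satisfy

$$
A_t=-A(\nabla v)^TA,\quad J_t=JA_{ij}\partial_jv_i,\quad b_t=(\gamma-1)bA_{ij}\partial_jv_i,\quad m_t=\nabla\tfrac12|v|^2. \tag{3.2}
$$

Let $U=(1,Y,D\chi)$. The right sides of (3.2) are linear in $\nabla U$, with coefficients polynomial in $U$ and independent of $\varepsilon$. For a large fixed integer $q$, set

$$
S=[U],\qquad \Theta(t,z)=\int_0^tS^q\,\partial_zS\,dt'.
$$

Since $U$ contains the constant $1$, lower powers of $S$ are majorized by constant multiples of higher ones.

By (1.3), $(v,h)$ is holomorphic in $(t/\varepsilon,x)$ and uniformly bounded on polydiscs of fixed radius centred on $\{0\}\times\overline\Omega$. On smaller polydiscs, $U$ is bounded and $Y-Y_*=O(\varepsilon)$, where $Y_*=(\mathrm{Id},1,1,u_0^\varepsilon)$. Cauchy estimates and integration of (3.2) give

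$$
S|_{t=0}+[Y_*]\ll\Phi,\qquad [Y-Y_*]\ll y:=\varepsilon_0\Phi+C\Theta. \tag{3.3}
$$

We work on an interval $[0,t_1]$ on which the solution is analytic and $\Theta(t,0)\le\theta$. For small $\theta$ and $\varepsilon_0$, (3.3) shows that $J$, $b$, $\beta$ and the eigenvalues of $G$ lie in $[\frac12,2]$.

### Step 2. Time derivatives

Fix $t_0$, and write $\tilde f=(f-f(t_0))/\varepsilon$ for $f=\beta,G,H$. At time $t_0$, a word without $Z$ annihilates $\tilde f$, while $Z\tilde f=f_t$. Hence, at that time,

$$
[\tilde f]\ll[f_t]_{k-1}\ll CS^{q}.
$$

For $j\ge1$, apply $Z^j$ to (3.1) and evaluate at $t_0$:

$$
\beta Z^{j+2}\chi-\operatorname{div}(G\nabla Z^j\chi)=\varepsilon F_j,\qquad F_j=Z^j\bigl(-\tilde\beta Z^2\chi+\operatorname{div}(\tilde G\nabla\chi+\tilde H)\bigr).
$$

The product rule gives

$$
\sum_n\max_{1\le j\le n+k}\|F_j\|\frac{z^n}{n!}\ll C[\tilde\beta]\,\partial_zS+C\partial_z\bigl([\tilde G]S+[\tilde H]\bigr)\ll CS^q\partial_zS .
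$$

Let $N_j^2=\int\bigl(\beta|Z^{j+1}\chi|^2+G\nabla Z^j\chi\cdot\nabla Z^j\chi\bigr)$. Test the equation with $Z^{j+1}\chi$, which vanishes on $\Sigma$, and divide by $\varepsilon$. We obtain

$$
N_j'\le C\|F_j\|+C\|(\beta_t,G_t)\|_{L^\infty}N_j .
$$

Since $t_0$ was arbitrary, integration yields

$$
\mathcal E\ll\Phi+C\Theta. \tag{3.4}
$$

### Step 3. Spatial derivatives

Write (3.1) as

$$
Z^2\chi-\Delta\chi=(1-\beta)Z^2\chi+\operatorname{div}\bigl((G-\mathrm{Id})\nabla\chi+H\bigr).
$$

Lemma 6, (3.3) and (3.4) give

$$
[D\chi]\ll\Phi\bigl(\Phi+\Theta+(\Phi+y)^4\bigr)+\Phi\,y(1+y)^2\,[D\chi].
$$

Fix $\theta$ and $\varepsilon_0$ so small that $\Phi y(1+y)^2\le\frac12$ at $(z,\Theta)=(0,4\theta)$. Summing a geometric series gives

$$
S\ll\Psi(z,\Theta). \tag{3.5}
$$

Here $\Psi$ is independent of $\varepsilon$, has nonnegative coefficients, and converges near $\{|z|\le z_0,\ |\Theta|\le3\theta\}$ for some $z_0\in(0,1]$. With $Q=\Psi^q(\Psi_z+\Psi_\Theta)$, it follows that

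$$
\Theta(t)\ll\int_0^tQ(z,\Theta)(1+\partial_z\Theta)\,dt'. \tag{3.6}
$$

### Step 4. Comparison

Let $\bar\Theta$ be the Cauchy–Kovalevskaya solution of

$$
\bar\Theta_t=Q(z,\bar\Theta)(1+\bar\Theta_z),\qquad \bar\Theta(0,z)=0.
$$

Its Taylor coefficients are nonnegative. Choose $(T,z_1)$ inside its domain of convergence, with $T>0$, $0<z_1\le z_0$ and $\bar\Theta(T,z_1)\le\theta/2$. We claim that $\Theta\ll\bar\Theta$ on $[0,t_1]$ if $t_1\le T$.

Let $\delta$ be the coefficientwise positive part of $\Theta-\bar\Theta$. The solution is analytic on a compact set, so there is $z_*\in(0,z_1]$, possibly depending on $\varepsilon$ and $t_1$, with $\Theta(t_1,z_*)\le2\theta$. Insert $\Theta\ll\bar\Theta+\delta$ in (3.6) and subtract the equation for $\bar\Theta$. For $0\le z<z'\le z_*$ we obtain

$$
\delta(t,z)\le K\int_0^t(\delta+\partial_z\delta)(t',z)\,dt'\le\frac{2K}{z'-z}\int_0^t\delta(t',z')\,dt'.
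$$

The last inequality uses the nonnegativity of the coefficients. If $\delta=0$ on $[0,t_0]$, then $N$ iterations give

$$
\delta(t,z_*/2)\le\frac{2\theta}{N!}\Bigl(\frac{4KN(t-t_0)}{z_*}\Bigr)^N .
$$

This tends to zero when $t-t_0<z_*/(4eK)$, and then every coefficient of $\delta(t)$ vanishes. Finitely many such time steps prove the claim.

Thus $\Theta(t,0)\le\theta/2$, which closes the bootstrap. By (3.5), $S(t,z_1)\le C$, and Sobolev embedding gives the asserted bounds. These bounds let us restart the Cauchy–Kovalevskaya theorem with a time step independent of the starting time. Hence the solution reaches $T$. Finally, $\|\eta-\mathrm{id}\|_{C^1}\le CT$, so $\eta(t)$ is a diffeomorphism after decreasing $T$. ∎

## 4. Proof of Theorem 2

For an admissible family,

$$
Z^{2j}h(0)=\Delta^jh_0^\varepsilon+O(\varepsilon),\qquad Z^{2j+1}h(0)=-\Delta^j\operatorname{div}u_0^\varepsilon+O(\varepsilon).
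$$

Together with (1.3), this proves necessity.

For sufficiency, note that $w_0$ and $\phi_0$ are analytic. For small $\ell>0$, the series

$$
\chi^0(\sigma)=\sum_{j\ge0}\Bigl(\frac{(i\sigma)^{2j}}{(2j)!}\Delta^j\phi_0-\frac{(i\sigma)^{2j+1}}{(2j+1)!}\Delta^jh_0\Bigr)
$$

is analytic on $[-\ell,\ell]\times\overline\Omega$ and vanishes on $\Sigma$. In this section $Z=-i\partial_\sigma$, which corresponds to $t=i\varepsilon\sigma$. Then $Z^2\chi^0=\Delta\chi^0$, and the operator $Z^2-\Delta$ is elliptic.

Let $\mu=1-|\sigma|/\ell$. Let $\mathfrak B_l$ be the Banach space of smooth complex functions on $(-\ell,\ell)\times\overline\Omega$ with finite norm

$$
\|f\|_{(l)}=\sum_{n\ge0}\frac{\tau^n}{n!}\bigl\|\mu^n|f|_{n+l}\bigr\|_{L^2_\sigma}.
$$

The operator $D:\mathfrak B_{l+1}\to\mathfrak B_l$ is bounded. For small $\tau>0$, both $\chi^0$ and $w_0$ belong to $\mathfrak B_{k+1}$.

**Lemma 7.** For small $\tau$:

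1. $\mathfrak B_{k-1}$ and $\mathfrak B_k$ are algebras.
2. The operator $Z^{-1}=i\int_0^\sigma$ is bounded from $\mathfrak B_{k-1}$ to $\mathfrak B_k$.
3. The operator $Z^2-\Delta$ has a bounded right inverse $\mathcal R:\mathfrak B_{k-1}\to\mathfrak B_{k+1}$ with $\mathcal Rg|_\Sigma=0$.

All these operations preserve the symmetry $f(-\sigma)=\overline{f(\sigma)}$.

*Proof.* (1) Apply the one-dimensional Sobolev inequality to $\mu^p\Gamma f$:

$$
\sup_\sigma\mu^p|f|_{p+l-1}\le C\bigl\|\mu^p|f|_{p+l}\bigr\|_{L^2_\sigma}+Cp\bigl\|\mu^{p-1}|f|_{p-1+l}\bigr\|_{L^2_\sigma}.
$$

Summing gives

$$
\sum_p\frac{\tau^p}{p!}\sup_\sigma\mu^p|f|_{p+l-1}\le C\|f\|_{(l)}. \tag{4.1}
$$

Now use (2.2).

(2) Distinguishing words with and without $Z$, we get

$$
|Z^{-1}f|_{n+k}\le|f|_{n+k-1}+\Bigl|\int_0^\sigma|f|_{n+k}\Bigr|.
$$

Hardy's inequality $\|\mu^n\int_0^\sigma F\|_{L^2}\le\frac{2\ell}{2n+1}\|\mu^{n+1}F\|_{L^2}$ then gives $\|Z^{-1}f\|_{(k)}\le(1+2\ell/\tau)\|f\|_{(k-1)}$.

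(3) Extend $g$ to $H^{k-1}(\mathbb R;L^2(\Omega))$ by a real bounded extension operator commuting with $\sigma\mapsto-\sigma$. Let $\chi=\mathcal Rg$ solve the Dirichlet problem $-\partial_\sigma^2\chi-\Delta\chi=g$ on $\mathbb R\times\Omega$. The $H^2$ estimate bounds $\partial_\sigma^jD\chi$ in $L^2$ by $C\|g\|_{(k-1)}$ for $j\le k$. By local elliptic regularity, $\chi$ is smooth on $(-\ell,\ell)\times\overline\Omega$.

Put $x_n=\|\mu^nD\partial_\sigma^{n+k}\chi\|_{L^2((-\ell,\ell)\times\Omega)}$. For $n\ge1$, differentiate the equation $n+k$ times in $\sigma$ and test with $(\mu-c)_+^{2n}\partial_\sigma^{n+k}\bar\chi$. Integrate the source by parts once in $\sigma$, use Cauchy–Schwarz, and let $c\downarrow0$. This gives

$$
x_n\le C\|\mu^n\partial_\sigma^{n+k-1}g\|_{L^2}+Cn\,x_{n-1}.
$$

If $C\tau\le\frac12$, then $\sum\tau^nx_n/n!\le C\|g\|_{(k-1)}$. Also,

$$
\|\mu^n\mathsf e_{n+k}\|_{L^2_\sigma}\le C\|g\|_{(k-1)}+\sum_{p\le n}x_p,
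$$

so $\sum\frac{\tau^n}{n!}\|\mu^n\mathsf e_{n+k}\|_{L^2_\sigma}\le C\|g\|_{(k-1)}$.

Finally, apply Lemma 6 at each $\sigma$. Multiply its $n$th coefficient by $\tau^n\mu^n$, use $\mu^n\le\mu^p$ for $p\le n$, take $L^2_\sigma$ norms, and sum. For $\tau$ below the radius of convergence of $\Phi$, this proves (3). The symmetry is clear from the constructions. ∎

Now take $Y=(A,J,m)$ and $Y_*=(\mathrm{Id},1,w_0)$. Write the corresponding equations in (3.2), with $v=A(m+\nabla\chi)$, as $ZY=\varepsilon\mathcal N(Y,\chi)$. After division by $b$, equation (3.1) becomes $Z^2\chi-\Delta\chi=g(Y,\chi)$, where

$$
\begin{aligned}
g(Y,\chi)={}&(1-J)Z^2\chi+\operatorname{div}\bigl(G(m+\nabla\chi)-w_0-\nabla\chi\bigr)\\
&-(\gamma-1)\varepsilon\,Z\chi\,\operatorname{div}\bigl(G(m+\nabla\chi)\bigr).
\end{aligned}
$$

Both $\mathcal N$ and $g$ are continuous polynomial maps $\mathfrak B_k\times\mathfrak B_{k+1}\to\mathfrak B_{k-1}$. Moreover, $g$ vanishes when $Y=Y_*$ and $\varepsilon=0$. Define

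$$
\hat Y=Y_*+\varepsilon Z^{-1}\mathcal N(Y,\chi),\qquad \hat\chi=\chi^0+\mathcal R\,g(\hat Y,\chi).
$$

Then $(\hat Y-Y_*,\hat\chi-\chi^0)$ is $\varepsilon$ times a polynomial map with bounded coefficients. For small $\varepsilon$, the map $(Y,\chi)\mapsto(\hat Y,\hat\chi)$ is therefore a contraction of the unit ball about $(Y_*,\chi^0)$. Its fixed point has the symmetry of Lemma 7 and lies within $O(\varepsilon)$ of the centre.

Set $v=A(m+\nabla\chi)$, $h=-Z\chi$ and $\eta=\mathrm{id}+\varepsilon Z^{-1}v$. Uniqueness for ordinary differential equations in $\sigma$ gives $A(\nabla\eta)^T=\mathrm{Id}$ and $J=\det\nabla\eta$. Reversing Step 1 of Section 3 shows that (1.2) holds with the present $Z$.

Consequently, the functions $Z^j(v,h)|_{\sigma=0}$ are exactly the initial derivatives computed from (1.2). They are real by symmetry, and $Z^jh=0$ on $\Sigma$. The bounds in (1.3) follow from (4.1) at $\sigma=0$. Finally, $(v,h)|_{\sigma=0}=(u_0,h_0)+O(\varepsilon)$. ∎

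## 5. Proof of Theorem 3

From now on, spatial derivatives are Eulerian and $Z=\varepsilon D_t$. The symbols $\int$ and $\int_\partial$ denote integrals over the current domain and its boundary. We usually omit the superscript $\varepsilon$.

We write $f=O(1)$ if $f\circ\eta^\varepsilon$ is bounded in every $C^N(\overline\Omega)$, uniformly in $t$ and $\varepsilon$. We call $f$ *slow* if both $f$ and $D_tf$ are $O(1)$. We write $f\approx g$ if $f-g\to0$ weakly-$*$. Two facts will be used repeatedly.

* Slow families converge strongly along subsequences, by Arzelà–Ascoli. They can therefore multiply weak limits.
* If $f$ and $Zf$ are $O(1)$, then $Zf\approx0$.

**Part (a).** By Theorem 1 and elliptic regularity, $u,h,r,\phi,w$ are $O(1)$ and $\eta^\varepsilon$ is slow. Put $B_{li}=\partial_iw_l-\partial_lw_i$. The momentum equation becomes

$$
\partial_tw+w\cdot\nabla w+B\nabla\phi+\nabla\pi=0,\qquad \pi=D_t\phi-\tfrac12|\nabla\phi|^2+\frac h\varepsilon. \tag{5.1}
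$$

On the boundary, $\phi=D_t\phi=h=0$. Therefore

$$
\Delta\pi=-\operatorname{div}(w\cdot\nabla w+B\nabla\phi),\qquad \pi|_\partial=-\tfrac12|\partial_\nu\phi|^2. \tag{5.2}
$$

Thus $\pi=O(1)$, and $w$ is slow.

Call $(\psi,s)$ an *acoustic pair* if both functions are $O(1)$, vanish on the boundary, and satisfy

$$
Z\psi=-s+O(\varepsilon),\qquad Zs=-\Delta\psi+O(\varepsilon).
$$

By (5.1) and the identity $Zr=-\rho\Delta\phi$, the pair $(\phi,r)$ is acoustic. Hence $r\approx0$ and $\Delta\phi\approx0$. The Dirichlet condition gives $\phi\approx0$, together with all its spatial derivatives. Passing to the limit in $\eta_t=u\circ\eta$, (5.1) and (5.2) proves (a).

**Part (b).** The total energy is conserved, and it equals

$$
\int\Bigl(\tfrac12\rho|u|^2+\rho\int_1^\rho\frac{p(s)}{s^2}\,ds\Bigr)=\tfrac12\int|w|^2+\tfrac12\int(|\nabla\phi|^2+r^2)+O(\varepsilon).
$$

So the limit defining $E$ is uniform in $t$, and $\frac12\int|w|^2+E$ is constant. By (1.4), $E'=-\int_\partial Pw\cdot\nu$.

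For an acoustic pair and a slow vector field $V$, compute $Z\int s\psi$ and $Z\int s\,V\cdot\nabla\psi$. Integration by parts gives equipartition and a Rellich identity:

$$
\int s^2\approx\int|\nabla\psi|^2,
$$

$$
\tfrac12\int_\partial(V\cdot\nu)|\partial_\nu\psi|^2\approx\int\partial_iV_l\,\partial_i\psi\,\partial_l\psi+\tfrac12\int(\operatorname{div}V)(s^2-|\nabla\psi|^2).
$$

Taking $V(y)=y$ yields

$$
\tfrac12\int_\partial(y\cdot\nu)|\partial_\nu\psi|^2\approx\tfrac12\int(|\nabla\psi|^2+s^2). \tag{5.3}
$$

Taking $V\circ\eta=A\hat\nu$, so that $V\cdot\nu\ge c>0$, yields

$$
\operatorname{w-lim}\int_\partial|\partial_\nu\psi|^2\le C\operatorname{w-lim}\int(|\nabla\psi|^2+s^2). \tag{5.4}
$$

For $(\phi,r)$, these say that $\int_\partial(y\cdot\nu)P=E$ and $\int_\partial P\le CE$. Hence $|E'|\le CE$, and (b) follows.

**Part (c).** Suppose that along some sequence, $\varepsilon\partial_\nu p=\partial_\nu r\le0$ throughout a time interval. Since $\partial_\nu r$ is bounded and tends weakly to zero, it tends to zero in $L^2$ on that interval.

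The pair $(r,-Zr)$ is acoustic, because $Z^2r=-Z(\rho\Delta\phi)=\Delta r+O(\varepsilon)$. By (5.3), $\nabla r\to0$ in $L^2$, and hence $r\to0$ in $L^2$. Equipartition for $(\phi,r)$ now gives $E=0$ on the interval. By (b), $E(0)=0$, a contradiction. ∎

## 6. Proofs of Theorem 4 and Corollary 5

For small $T$, the eigenvalues $\omega_j^2$ of $\Omega_t^\varepsilon$ with $j\in\mathcal J$ remain simple and uniformly isolated. By the implicit function theorem and elliptic regularity, $\omega_j$ and $e_j$ are slow. Condition (N), when assumed, also persists uniformly. It is not used before Step 3.

### Step 1. The mode equations

Let $\phi_j=\int\phi e_j$ and $r_j=\int re_j$. Define $K_jf$ by

$$
(-\Delta-\omega_j^2)K_jf=f-\langle f,e_j\rangle e_j,\qquad K_jf|_\partial=0,\qquad K_jf\perp e_j.
$$

Then $K_j:L^2\to H^2$ is bounded, and $K_je_j=0$.

Differentiate the eigenvalue problem in time. We have $\partial_te_j=-(u\cdot\nu)\partial_\nu e_j$ on the boundary and $\int e_j\partial_te_j=0$. Green's formula gives Hadamard's formulas

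$$
2\omega_j\dot\omega_j=-\int_\partial(u\cdot\nu)|\partial_\nu e_j|^2,\qquad \int f\,\partial_te_j=\int_\partial(u\cdot\nu)\,\partial_\nu e_j\,\partial_\nu K_jf. \tag{6.1}
$$

Next use (5.1), (5.2) and the identities

$$
\partial_tr=-\varepsilon^{-1}\Delta\phi-\operatorname{div}(ru),\qquad h=r+\tfrac{\gamma-2}2\varepsilon r^2+O(\varepsilon^2).
$$

They give

$$
\dot\phi_j=-\frac{r_j}\varepsilon+f_j+O(\varepsilon),\qquad \dot r_j=\frac{\omega_j^2\phi_j}\varepsilon+g_j, \tag{6.2}
$$

where

$$
\begin{aligned}
f_j={}&\omega_j^{-2}\Bigl(\tfrac12\int_\partial|\partial_\nu\phi|^2\partial_\nu e_j-\int(w\cdot\nabla w+B\nabla\phi)\cdot\nabla e_j\Bigr)\\
&-\int\Bigl(w\cdot\nabla\phi+\tfrac12|\nabla\phi|^2+\tfrac{\gamma-2}2r^2\Bigr)e_j+\int_\partial(u\cdot\nu)\,\partial_\nu e_j\,\partial_\nu K_j\phi,\\
g_j={}&\int r\,u\cdot\nabla e_j+\int_\partial(u\cdot\nu)\,\partial_\nu e_j\,\partial_\nu K_jr .
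\end{aligned}
$$

Substitute $u=w+\nabla\phi$. Then $f_j$ and $g_j$ are polynomials of degree at most two in $(\phi,r)$, with slow coefficients. They have two properties.

* **(Q)** Their quadratic parts are bounded by $C\bigl(\int|\nabla\phi|^2+\int r^2+\int_\partial|\partial_\nu\phi|^2\bigr)$.
* **(L)** The linear part of $f_j$ depends only on $\phi$ and vanishes at $\phi=e_j$. The linear part of $g_j$ depends only on $r$ and vanishes at $r=e_j$.

Property (L) follows from the antisymmetry of $B$, the identity $\int e_j\,w\cdot\nabla e_j=0$, and $K_je_j=0$.

Set $a_j=\omega_j\phi_j+ir_j$ and $I_j^\varepsilon=|a_j|^2/(2\omega_j)$. By (6.2), $Za_j=i\omega_ja_j+O(\varepsilon)$ and

$$
\dot I_j^\varepsilon=\frac{\dot\omega_j}{2\omega_j^2}\operatorname{Re}(a_j^2)+f_j\operatorname{Re}a_j+\frac{g_j}{\omega_j}\operatorname{Im}a_j+O(\varepsilon). \tag{6.3}
$$

Along a subsequence, $I_j^\varepsilon$ therefore converges uniformly to a Lipschitz function $I_j(t)$.

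### Step 2. Averaging

The remainders

$$
\phi^\perp=\phi-\sum_{j\in\mathcal J}\phi_je_j,\qquad r^\perp=r-\sum_{j\in\mathcal J}r_je_j
$$

form an acoustic pair. A monomial $\mathsf m$ in the $a_j,\bar a_j$ satisfies $Z\mathsf m=i\xi\mathsf m+O(\varepsilon)$, where $\xi$ is the corresponding signed sum of frequencies. There are two averaging rules.

**(A1)** If $\xi$ stays away from zero, then $\mathsf m\approx0$. This follows from $Z\mathsf m\approx0$.

**(A2)** If $\xi^2$ stays away from the eigenvalues with index outside $\mathcal J$, then $\mathsf m\phi^\perp$ and $\mathsf m r^\perp$ tend weakly-$*$ to zero in every $L^\infty_tH^N$.

To prove (A2), let $(\psi,s)$ be a weak limit of this pair of products. Applying $Z$ to the products gives $s=i\xi\psi$ and $\Delta\psi=i\xi s$. Thus $-\Delta\psi=\xi^2\psi$. Since $\psi$ vanishes on the boundary and is orthogonal to all $e_j$ with $j\in\mathcal J$, we get $\psi=s=0$.

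Let $P^\perp$ and $E^\perp$ be defined from the remainder as $P$ and $E$ were from $(\phi,r)$. Expand $|\partial_\nu\phi|^2$ using $\phi_j=\operatorname{Re}a_j/\omega_j$. Simplicity of the eigenvalues, (A1), (A2) and (5.4) give

$$
P=\sum_{j\in\mathcal J}\frac{I_j(t)}{2\omega_j}|\partial_\nu e_j|^2+P^\perp,\qquad P^\perp\ge0,\qquad \int_\partial P^\perp\le CE^\perp. \tag{6.4}
$$

Moreover, $E^\perp=E-\sum\omega_jI_j$ is Lipschitz, and $E^\perp(0)=0$.

**Proof of Corollary 5.** Take $\mathcal J=\{1\}$; the first eigenvalue is always simple. Suppose the limit solves the classical problem on $(0,t_0)$. Its two pressures have the same gradient, so $P(t,\cdot)$ is constant on $\partial\Omega_t$ for almost every $t<t_0$.

Let $t\to0$ in (6.4). Since $E^\perp(t)\to0$ and $I_1(0)>0$, the function $|\partial_\nu e_1|$ is constant on $\Sigma$. Serrin's theorem [17] states that a bounded connected $C^2$ domain is a ball if it carries a positive solution of $\Delta e+\omega^2e=0$ with zero Dirichlet data and constant normal derivative. This contradicts the hypothesis. ∎

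### Step 3. Conservation of the actions

Assume (N). Expand (6.3) in the amplitudes and the remainder. Every term contains $a_j$ or $\bar a_j$, and there are three types.

1. *Terms without the remainder.* These are monomials of degree one, two or three with slow coefficients. By (L), the monomial $|a_j|^2$ does not occur. All other frequencies are nonzero, by simplicity in degree two and by (N) in degree three. These terms vanish weakly by (A1).

2. *Terms linear in the remainder.* Their monomials have frequency $\pm\omega_j$ or $\pm\omega_j\pm\omega_l$. They vanish weakly by (A2).

3. *Terms quadratic in the remainder.* Their weak limits are bounded by $CE^\perp$, by (Q) and (5.4).

Hence $|\dot I_j|\le CE^\perp$. Theorem 3(b), (6.4) and Hadamard's formula on the limit domain give

$$
\dot E^\perp=-\int_\partial P^\perp\,w\cdot\nu-\sum_j\omega_j\dot I_j\le CE^\perp .
$$

By Gronwall's inequality, $E^\perp=0$. Thus $P^\perp=0$ and every $I_j$ is constant. This proves (1.5) and the conservation law.

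### Step 4. Uniqueness of the limit

Take two subsequential limits. Both solve (1.4)–(1.5) and satisfy the spatial analytic bounds of Theorem 1. Write $v=w\circ\eta$, and let $\delta$ denote differences of Lagrangian quantities. Fix $N>d$ and put

$$
\mathsf D=\|\delta\eta\|_{H^{N+1}(\Omega)}+\|\delta v\|_{H^N(\Omega)},\qquad \mathsf D_\Sigma=\|\delta\eta\|_{H^{N+3/2}(\Sigma)}+\|\delta v\|_{H^{N+1/2}(\Sigma)}.
$$

We have $\Delta w_l=\partial_iB_{li}$ and Cauchy's vorticity formula $B\circ\eta=AB(0)A^T$. The Dirichlet estimate therefore gives

$$
\|\delta v\|_{H^{N+1}}\le C(\mathsf D+\mathsf D_\Sigma).
$$

To estimate $\delta P$, parametrize each domain by the harmonic extension of $\eta|_\Sigma$. For small $T$ these extensions are diffeomorphisms close to the identity, and they differ by at most $C\mathsf D_\Sigma$ in $H^{N+2}$. By the implicit function theorem, a simple eigenvalue and its pulled-back eigenfunction in $H^{N+2}$ depend Lipschitz continuously on such a parametrization. Hence $\|\delta P\|_{H^{N+1/2}(\Sigma)}\le C\mathsf D_\Sigma$.

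Since $\Delta\pi=-\operatorname{tr}(\nabla w)^2$, it follows that $\|\delta\pi\|_{H^{N+1}}\le C(\mathsf D+\mathsf D_\Sigma)$. The equations $\eta_t=v$ and $v_t=-(\nabla\pi)\circ\eta$ now give

$$
\mathsf D'\le C(\mathsf D+\mathsf D_\Sigma).
$$

Let $\Lambda=(1-\Delta_\Sigma)^{1/2}$, and let $f$ be $\Lambda^{N+1/2}(\delta\eta|_\Sigma)$ or $\Lambda^{N-1/2}(\delta v|_\Sigma)$. In $L^2(\Sigma)$, the trace theorem gives $\|f\|\le C\mathsf D$, and analyticity gives $\|\Lambda^nf\|\le C^{n+1}n!$. Therefore

$$
\|\Lambda f\|\le\|f\|^{1-1/n}\|\Lambda^nf\|^{1/n}\le Cn\,\mathsf D^{1-1/n}.
$$

Choosing $n$ comparable to $\log(e+1/\mathsf D)$ gives

$$
\mathsf D'\le C\mathsf D\log(e+1/\mathsf D).
$$

Since $\mathsf D(0)=0$, Osgood's lemma gives $\mathsf D=0$. All subsequential limits coincide, so the whole family converges. ∎
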